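# Homotopy invariance of perturbative Chern–Simons theory and of rational configuration spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the perturbative Chern–Simons invariants of a closed oriented manifold of dimension at least four, defined by configuration space integrals, are homotopy invariants. This holds to all loop orders and for every fundamental group. The main step identifies the one-loop term with a noncommutative Reidemeister torsion. We deduce that the rational homotopy types of the configuration spaces of such a manifold depend only on its homotopy type. We also prove the Lambrechts–Stanley conjecture over $\mathbb Q$ for smooth manifolds in these dimensions.

## 1. Introduction

Unless stated otherwise, manifolds are smooth, closed, connected, oriented and of dimension $n\ge4$. The rational (or real) homotopy type of a space means the quasi-isomorphism type of Sullivan's algebra $A_{PL}$ (or of its real version), whatever the fundamental group.

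Let $V$ be a finite-dimensional cyclic $L_\infty$ algebra whose pairing has parity opposite to $n$. Perturbative Chern–Simons theory produces a quantum $L_\infty$ algebra $\mathfrak g^q(M,V)$ on $H(M)\otimes V$ [Co]. Braun and Lazarev [BL] proved that its genus zero part is a homotopy invariant of $M$. They left open whether the whole structure is.

When defined by configuration space integrals, these structures are all specializations of one invariant, the partition function $Z_M$ of Campos and Willwacher [CW]. This invariant also determines the real homotopy types of the ordered configuration spaces $\mathrm{Conf}_r(M)$.

### Previous results

* If $H^1(M;\mathbb R)=0$, the loop terms of $Z_M$ are trivial for degree reasons. The real homotopy type of $M$ then determines that of $\mathrm{Conf}_r(M)$ [CW]. For simply connected $M$, Idrissi [I1] proved over $\mathbb R$ that the model conjectured by Lambrechts and Stanley [LS3] is valid.
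* The question over $\mathbb Q$ is [FHT, §39, Problem 8]. Rational models are known for smooth projective varieties [Kr], for two points under additional hypotheses [LS1, CB], and for parallelized manifolds [Wi]. Idrissi [I2] recently proved integral homotopy invariance for at most $c$ points in a $c$-connected manifold, $c\ge2$.
* If $H^1(M;\mathbb R)\ne0$, loop terms survive. Following the classical picture of Schwarz and Witten, Naef [Na] suggested that the one-loop term of $Z_M$ is an expansion of Reidemeister torsion, as in the cellular theory of [CMR]. Naef and Safronov [NS] recovered the Dennis trace of the simple homotopy type from configurations of two points.
* Related structures are not homotopy invariant. Examples are the integral homotopy type of $\mathrm{Conf}_2$ [LoS] and the string coproduct [Na], both for three-dimensional lens spaces.

### New results

**Theorem A.** *Let $f:M\to N$ be an orientation-preserving homotopy equivalence. Identify the cohomologies by $f^*$. Then $Z_M$ and $Z_N$ are homotopic. Consequently $\mathfrak g^q(M,V)$ and $\mathfrak g^q(N,V)$ are equivalent quantum $L_\infty$ algebras for every strictly unimodular $V$.*

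Strict unimodularity is automatic when $n$ is odd. When $\chi(M)\neq0$, some unimodularity hypothesis is needed for a quantum lift to exist [BL]. When $\chi(M)=0$ it can be dropped (Remark 6).

**Theorem B.** *For every traceless nilpotent flat connection on $M$, the one-loop term of $Z_M$ is the logarithm of Reidemeister torsion. These torsions and the oriented real homotopy type of $M$ determine $Z_M$ up to homotopy.*

The precise statements are Theorems 4 and 5.

**Theorem C.** *Let $r\geq1$.*

1. *If $M$ and $N$ are homotopy equivalent, then $\mathrm{Conf}_r(M)$ and $\mathrm{Conf}_r(N)$ have the same rational homotopy type.*
2. *If $H^1(M;\mathbb Q)=0$ and $P$ is a rational Poincaré duality model of $M$, then the Lambrechts–Stanley algebra $G_P(r)$ is a model of $\mathrm{Conf}_r(M)$ over $\mathbb Q$.*

Simply connected manifolds have Poincaré duality models [LS2]. So part 2 answers the problem in [FHT] for smooth manifolds, since in dimensions two and three the only simply connected ones are spheres.

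**Scope.** I use the configuration space definition of the invariants, as in [Ko, CM, CW]. I do not compare it with the heat kernel regularization of [Co]. Theorem A includes the constant terms, and in that form it fails for $n=3$. There the framing-corrected two-loop constant is a nonzero multiple of the Casson–Walker invariant (see [Le]), which separates $L(7,1)$ from $L(7,2)$. I do not treat $n=3$ modulo constants.

## 2. Graphs and partition functions

This section recalls standard constructions [Ko, CW, I1, CILW] in the form we need. Signs follow the Koszul rule, and cdga means $\mathbb Z$-graded commutative dg algebra. Put $B=\mathbb R[s,ds]$. A *family* is an object over $B$, and its differential includes that of $B$.

### 2.1 The graph algebra

Let $H$ be a connected real Poincaré duality algebra of dimension $n$, with orientation $\epsilon$. Let $A$ be a cdga with a graded linear map $i$ from $H$ to its cocycles, with $i(1)=1$. The universal example is $A_H=\mathrm{Sym}(H^{>0})$. We call $A$ a *model* if it is nonnegatively graded and $i$ induces an algebra isomorphism $H\cong H(A)$.

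Subscripts indicate tensor factors, and the symbol $\int_v$ has degree $-n$. Normalize the diagonal class $\Delta\in H\otimes H$ by $(-1)^{n+1}\int_v\Delta_{uv}a_v=a_u$, reading $\int_v$ as $\epsilon$. We also regard $\Delta$ as an element of $A\otimes A$.

For a finite set $U$, let $\mathcal F(U)$ be spanned by formal expressions $\int_{v_1}\cdots\int_{v_k}\gamma$, up to renaming and reordering the $v_j$. Here $\gamma$ is a product of decorations $a_u$ with $a\in A$ and of graded commuting symbols $\phi_{uv}=(-1)^n\phi_{vu}$ of degree $n-1$. The indices range over $U\sqcup\{v_1,\dots,v_k\}$, and $\phi_{uu}=0$.

These expressions are decorated graphs with external vertices $U$ and internal vertices $v_j$. They form a cdga. The differential is given by $d_A$, by $d\phi_{uv}=\Delta_{uv}$, and by the formal Stokes formula

$$
d\int_v\gamma=(-1)^n\int_v d\gamma+\sum_{u\in U}\frac{\partial\gamma}{\partial\phi_{uv}}\Big|_{v=u},\qquad \gamma\in\mathcal F(U\sqcup\{v\}).\tag{1}
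$$

Thus $d$ differentiates a decoration, cuts an edge, or contracts an edge with an internal end.

A *partition function* is a cdga map $Z:\mathcal F(\emptyset)\to\mathbb R$. If $A$ is a model, we require $Z(\int_v a_v)=\epsilon[a]$ for cocycles $a$. A *homotopy* is a cdga map $\mathcal F(\emptyset)\to B$. In either case, let $\mathcal R_Z(U)$ be the base change of $\mathcal F(U)$ along $Z$, so that components without external vertices are evaluated by $Z$.

On $\mathcal R_Z(\{u\})$ define an operator $K$, and a chain map $p$ to $H$ or $B\otimes H$, by

$$
K\gamma=\int_v\phi_{uv}\gamma_v,\qquad ip\,\gamma=(-1)^{n+1}\int_v\Delta_{uv}\gamma_v .
$$

Formula (1) gives

$$
[d,K]=1-ip.\tag{2}
$$

### 2.2 Configuration space integrals

Let $\alpha:A\to\Omega(M)$ be a cdga map such that $\alpha i$ induces an oriented algebra isomorphism $H\cong H(M)$. Let $\mathrm{FM}_2$ be the real blow-up of the diagonal in $M^2$. A *propagator* is a form $\phi\in\Omega^{n-1}(\mathrm{FM}_2)$ with $d\phi=\alpha\Delta$ and $\phi_{vu}=(-1)^n\phi_{uv}$.

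The Gysin sequence shows that propagators exist and that

$$
H^{n-1}(M^2)\cong H^{n-1}(\mathrm{FM}_2).\tag{3}
$$

By Stokes' theorem the integral operator of $\phi$ satisfies $[d,K]=c-ip$ for a constant $c$. Passing to cohomology gives $c=1$.

**Lemma 1.** *Integration defines cdga maps $\mathcal F(U)\to\Omega(\mathrm{Conf}_U M)$, natural in $U$. The same holds in families.*

*Proof.* Apply Stokes' theorem on the Fulton–MacPherson compactification. Consider the face where a set $S$ of vertices collides. The product of the edges inside $S$ is a form on a bundle over $M$, or over $[0,1]\times M$. The fibre consists of configurations in $\mathbb R^n$ modulo translation and scaling. All other factors are pulled back from the configuration in which $S$ is collapsed.

If $|S|=2$ and there is exactly one edge, we get the contraction term in (1). Otherwise the fibre integral vanishes, for one of four reasons.

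(a) There is no edge, or $|S|\ge3$ and some vertex has at most one neighbour in $S$. Then a nonzero vertical vector field annihilates the form.

(b) Some vertex $v$ has exactly two edges $\phi_{uv}\phi_{vw}$ in $S$, with $u\ne w$. Kontsevich's involution $x_v\mapsto x_u+x_w-x_v$ exchanges these factors, with sign $(-1)^{n-1}$. It changes the orientation by $(-1)^n$.

(c) $|S|=2$ and there is a double edge. This is zero for even $n$. For odd $n$ the antipodal map preserves the form and reverses the orientation.

(d) All valences in $S$ are at least three. The fibre integral then has degree at least $\frac32|S|(n-1)-(n|S|-n-1)>n+1$. ∎

Note that (a) and (b) do not use the symmetry of $\phi$.

For $U=\emptyset$ we obtain a partition function $Z_{M,\phi}$. For $A=A_H$ it is the invariant $Z_M$.

**Lemma 2.** *The homotopy class of $Z_M$ does not depend on the representatives $\iota=\alpha i$ or on $\phi$.*

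*Proof.* For $h:H\to\Omega(M)$ of degree $-1$, take the family $\iota+d(sh)$. Extend $\phi$ by adding the integral over $[0,s]$ of the $ds$-component of $\Delta$. This reduces us to two propagators for the same $\iota$.

Now take $h=\iota b$, with $b:H\to H$ of degree $-1$. This changes $\phi$ by $\pm(b\otimes1+1\otimes b)\Delta$. By (3), this realizes any class in $H^{n-1}(\mathrm{FM}_2)$ with the required symmetry. A remaining exact difference $d\mu$ is removed by the family $\phi+d(s\mu)$. ∎

### 2.3 The quantum $L_\infty$ algebra

Let $V$ be strictly unimodular, with Hamiltonian $m$. Form the usual Feynman sum $\mathcal S$ over connected graphs:

* put $m$ at each vertex;
* put $\phi_{uv}$ times the inverse pairing on each edge;
* put the field in $H\otimes\Pi V$ in the remaining slots;
* give the graph the weight $\hbar^{\text{loops}}/|\mathrm{Aut}|$.

The coefficients of $\mathcal S$ lie in the algebra $\mathcal F(\emptyset)$ for $A_H$, and

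$$
(d+d_V)\mathcal S+\hbar\Delta_{BV}\mathcal S+\tfrac12\{\mathcal S,\mathcal S\}=0 .
$$

Indeed, cutting edges cancels the BV terms that join distinct vertices. Contracting edges cancels $d_V$, by the classical master equation. The BV term at a single vertex vanishes by strict unimodularity.

By definition, $\mathfrak g^q(M,V)$ is the solution $Z_M(\mathcal S)$ of the quantum master equation. A homotopy of partition functions gives a homotopy of solutions. This is an equivalence of quantum $L_\infty$ algebras [BL, §6 and Appendix A].

## 3. The torsion of a partition function

Let $\Lambda=\mathbb R\oplus J$ be a finite-dimensional algebra, where $J$ is a nilpotent ideal. Let $\mathrm{tr}:\Lambda\to\mathbb R$ be a linear form vanishing on commutators. Then $\mathfrak n=J\cap\ker\mathrm{tr}$ is a nilpotent Lie algebra.

A *flat connection* in a model $A$ is a choice of $(\Lambda,\mathrm{tr})$ and of $\omega\in A^1\otimes\mathfrak n$ with $d\omega+\omega^2=0$. It defines a complex of right $\Lambda$-modules $A_\omega=(A\otimes\Lambda,d+\omega)$. A map of complexes of free $\Lambda$-modules is a quasi-isomorphism whenever its reduction modulo $J$ is one.

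For an invertible matrix $F$ over $\Lambda$ with reduction $\bar F$, put

$$
\ell(F)=\mathrm{tr}\,\mathrm{Tr}\log(F\bar F^{-1}).
$$

By the Campbell–Hausdorff formula, $\ell$ is a homomorphism $K_1(\Lambda)\to\mathbb R$. It vanishes on real matrices and on $\exp\mathfrak n$.

For a homotopy equivalence $F$ of finite based free complexes, let $\ell(F)$ be $\ell$ of its torsion. We normalize it to equal $\sum_j(-1)^j\ell(F^j)$ for isomorphisms. It is homotopy invariant, and additive under composition and filtrations [Mi].

A *volume* on $A_\omega$ is an equivalence class of pairs $(q,w)$. Here $q$ is a quasi-isomorphism from $A_\omega$ to a finite based free complex, $w$ is a real number, and

$$
(q,w)\sim(q',w')\iff w-w'=\ell(q'q^{-1}).
$$

The inverse is taken in the derived category.

Suppose $\alpha:A\to\Omega(M)$ is a quasi-isomorphism. Triangulate $M$ smoothly, and give each simplex a flat frame with values in $\exp\mathfrak n$. Integration gives a map $q$ from $A_\omega$ to twisted simplicial cochains. The *Reidemeister volume* $\mathrm{vol}_M(\omega)$ is the class of $(q,0)$. It is independent of the choices, by subdivision invariance and because $\ell(\exp\mathfrak n)=0$.

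### Perturbation and wheels

Suppose $[d,K]=1-ip$, where $i$ and $p$ are chain maps from and to a finite-dimensional complex $C$. Put

$$
X=\omega(1+K\omega)^{-1},\qquad \delta=pXi,\qquad i_\omega=i-KXi,\qquad p_\omega=p-pXK .
$$

Differentiating $X=\omega-\omega KX$ gives $[d,X]=-XipX$. It follows that $d_C+\delta$ is a differential on $C\otimes\Lambda$, that $i_\omega$ and $p_\omega$ are chain maps, and that

$$
[d+\omega,\;K-KXK]=1-i_\omega p_\omega .
$$

These are the perturbation lemma formulas. They need no side conditions.

For $k\ge2$, define the *wheel* $\mathrm{Str}(a^1K\cdots a^kK)$ by writing the kernel of this operator, identifying its two variables, and integrating. For smooth kernels this rule computes the supertrace, so wheels have the same graded cyclic symmetry. The *one-loop term* is the finite sum

$$
W(\omega)=\sum_{k\ge2}\frac{(-1)^{k-1}}{k}\,\mathrm{tr}\,\mathrm{Str}\,(\omega K)^k .
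$$

Differentiate using $[d,\omega K]=-\omega^2K-\omega+\omega ip$. The first two terms telescope. The leftover term, which contracts an edge of the two-vertex wheel, is zero. Also $\mathrm{tr}\,\mathrm{Str}_C(p\omega i)=0$, because $\mathrm{tr}\,\omega=0$. Hence

$$
dW=\mathrm{tr}\,\mathrm{Str}_C\,\delta.\tag{4}
$$

Apply this to (2), with $C=H$. The map $p:A\to H$ induces the identity on cohomology. So every partition function $Z$ on a model defines a volume

$$
\mathrm{vol}_Z(\omega)=\big[\,p_\omega|_{A_\omega},\;Z(W(\omega))\,\big].
$$

**Lemma 3.** *In a family satisfying (4), the pairs $(p_\omega,W)$ at $s=0$ and $s=1$ define the same volume. In particular, homotopic partition functions have the same volumes.*

*Proof.* Write $\delta=\delta_s+ds\,\xi_s$, and solve $\dot T_s=-\xi_sT_s$ with $T_0=1$. Since $(d_B+d_C+\delta)^2=0$, conjugation by $T$ turns this differential into $d_B+d_C+\delta_0$.

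So the two ends of $T^{-1}p_\omega$ are chain homotopic, that is, $p_\omega|_{1}\simeq T_1\,p_\omega|_{0}$. By (4),

$$
\ell(T_1)=-\int_0^1\mathrm{tr}\,\mathrm{Str}\,\xi_s\,ds=W|_0-W|_1 .\qquad∎
$$

## 4. The one-loop term is Reidemeister torsion

**Theorem 4.** *For every propagator and every flat connection, $\mathrm{vol}_{Z_{M,\phi}}(\omega)=\mathrm{vol}_M(\omega)$. Equivalently,*

$$
Z_{M,\phi}(W(\omega))=\ell\big(q\,i_\omega:(H\otimes\Lambda,\delta)\to C^*(M;\omega)\big).
$$

We deform $\phi$ to an asymmetric propagator that only points downhill for a Morse function, so that no wheel can close up. The idea of Morse-theoretic propagators is due to Fukaya [Fu].

*Proof.* It suffices to treat $A=\Omega(M)$. A *parametrix* consists of:

* a finite-dimensional real complex $C$ and a quasi-isomorphism $i:C\to\Omega(M)$;
* a chain map $p:\Omega(M)\to C$, given by integration against smooth forms and inverse to $i$ on cohomology;
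* a form $\phi\in\Omega^{n-1}(\mathrm{FM}_2)$, with no symmetry assumed, such that $d\phi$ is the kernel of $(-1)^{n+1}ip$.

As in §2.2, we have $[d,K]=1-ip$. So each parametrix defines a volume $[p_\omega,W]$.

**Step 1: this volume does not depend on the parametrix.** Formula (4) holds for families of parametrices. Indeed, in a wheel with at least three vertices, cases (a) and (b) of Lemma 1 remove every face except the edge contractions. The face of the two-vertex wheel has the factor $\mathrm{tr}\,\omega^2=0$.

Adding an acyclic summand to $C$, with zero components of $i$ and $p$, does not change the volume. So we may assume that two given parametrices have the same $C$, and that their maps $i$ agree on cohomology. We join them by three families.

1. Use $i+[d,sh]$ and $p+[d,sh']$, where $h'$ is given by smooth forms, and extend $\phi$ as in Lemma 2. This makes $i$ and $p$ agree.
2. For a chain map $b:C\to C$ of degree $-1$, use $i+ds\,ib$, $p$ and $K-s\,ibp$. By (3) and Poincaré duality, a suitable $b$ makes the difference of the two forms $\phi$ exact.
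3. Use $\phi+d(s\mu)$ to remove that difference.

Lemma 3 now proves Step 1.

The volume is also compatible with gauge transformations $e^\zeta$, where $\zeta\in\Omega^0(M)\otimes\mathfrak n$. To see this, apply the proof of Lemma 3 to the family of connections $e^{-s\zeta}(d+\omega)e^{s\zeta}$, composing its map $p_\omega$ with $e^{-s\zeta}$. The Reidemeister volume is compatible with these transformations by its definition.

**Step 2: a downhill parametrix.** Choose a Morse function $f$ with critical points $x_1,\dots,x_m$ and critical values $c_1<\dots<c_m$. Use a metric that is Euclidean in Morse charts. Choose small round open balls $D_j$ about the $x_j$ such that the intervals $f(\bar D_j)$ are disjoint. After a gauge transformation, $\omega=0$ on $D=\bigcup D_j$.

Put

$$
Y_j^+=\{f>c_j\}\cup D_j,\qquad Y_j^-=\{f<c_j\}\cup D_j,
$$

$$
O'=\bigcup_jY_j^+\times Y_j^-,\qquad O=O'\cup\{(x,y):f(x)>f(y)\}.
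$$

The sets $Y_j^+$ decrease with $j$ and are preserved by the upward gradient flow. The sets $Y_j^-$ increase with $j$. For $(x,y)\in O$ the definitions give:

(i) if $x,y\notin D$, then $f(x)>f(y)$;

(ii) if $y\in Y_j^+\setminus D$, then $f(x)>c_j$.

We construct a parametrix whose form $\phi$ vanishes at all pairs of distinct points outside $O$.

For small $\varepsilon>0$, the image of the section $-\varepsilon\nabla f$ has a neighbourhood $\mathcal N\subset TM$ with the following property: $(x,\exp_x t\xi)\in O$ for all $\xi\in\mathcal N_x$ and $0<t\le1$. Indeed, near $x_j$ both points lie in $D_j$, and elsewhere $f$ decreases.

Take a Thom form $\Theta$ compactly supported in $\mathcal N$. Through the exponential map, and with the appropriate sign, it is a form in $\Omega_c(O)$ representing $\Delta$. Integrating it along rays from infinity gives a smooth form $\phi_0$ on $\mathrm{FM}_2$ with $d\phi_0=\Theta$. This form vanishes at pairs of distinct points outside $O$.

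It remains to make $\Theta$ of finite rank. Flowing the first coordinate upward preserves $O$ and $O'$. It carries every point of $O$ into $O'$, because every trajectory converges to a critical point. By compactness, $\Theta$ is cohomologous in $\Omega_c(O)$ to a form in $\Omega_c(O')$.

Let $M_j$ be the closed sublevel set at a level between $f(\bar D_j)$ and $f(\bar D_{j+1})$, with $M_0=\emptyset$ and $M_m=M$. The flow shows that $Y_j^+\subset M\setminus M_{j-1}$ is a homotopy equivalence. So $\Omega_c(Y_j^+)/\Omega_c(Y_{j+1}^+)$ computes $H(M_j,M_{j-1})$, which is one-dimensional.

By descending induction we obtain a complex $C$ with basis $e_1,\dots,e_m$ and a chain map $i$ that restricts to quasi-isomorphisms

$$
\langle e_j,\dots,e_m\rangle\to\Omega_c(Y_j^+).
$$

The induced map

$$
\bigoplus_j e_j\otimes\Omega_c(Y_j^-)\to\Omega_c(O')
$$

is a quasi-isomorphism. This follows from Künneth and Mayer–Vietoris, because $Y_j^+\times Y_j^-$ meets the union of the preceding products in $Y_j^+\times Y_{j-1}^-$.

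We can therefore add an element of $\Omega_c(O)$ to $\phi_0$ and obtain $\phi$ with $d\phi=\sum_j i(e_j)\otimes\beta_j$, where $\sum_j e_j\otimes\beta_j$ is a cocycle. This cocycle defines $p$. Since $d\phi$ represents $\Delta$ on $M^2$, the map $p$ is inverse to $i$ on cohomology.

**Step 3: evaluation.** By (i), the integrand of a wheel can be nonzero at distinct points $y_1,\dots,y_k$ only if $f(y_1)>\dots>f(y_k)>f(y_1)$. So $W=0$.

By (ii), if a form $a$ vanishes outside $Y_j^+$, then $K\omega a$ vanishes on $\{f\le c_j\}$. Hence $i_\omega e_j=ie_j$ on $\{f\le c_j\}$.

Choose a triangulation in which the $M_j$ are subcomplexes. Then $q\,i_\omega$ is filtered. Its graded pieces are quasi-isomorphisms

$$
e_j\Lambda\to C^*(M_j,M_{j-1};\omega).
$$

The pair $(M_j,M_{j-1})$ consists of one handle. So the torsion of this piece is, up to inversion, the integral of $i_\omega e_j$ over the core disc in a flat frame [Mi, §9].

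The core lies in $\{f\le c_j\}$. There $i_\omega e_j$ is a real form supported in $D_j$, and on $D_j$ the flat frame can be taken to be $1$. The integral is therefore a nonzero real number, on which $\ell$ vanishes. Thus $\ell(q\,i_\omega)=0=W$. ∎

## 5. Torsion is a complete invariant

**Theorem 5.** *Let $A$ be a model, $\alpha:A\to\Omega(M)$ an oriented quasi-isomorphism, and $Z$ any partition function on $A$. Then $Z$ is homotopic to $Z_{M,\phi}$ for some propagator $\phi$ if and only if $\mathrm{vol}_Z(\omega)=\mathrm{vol}_M(\omega)$ for all flat connections $\omega$ in $A$. If $H^1=0$, such a homotopy always exists.*

*Proof.* Necessity follows from Lemma 3 and Theorem 4. We prove sufficiency.

Write $\mathcal F(\emptyset)=\mathrm{Sym}\,\mathcal G$, where $\mathcal G=\bigoplus_g\mathcal G_g$ is spanned by connected graphs and $g$ is the loop order. Let $d_Z:\mathcal G\to\mathcal G$ be the linearization of $d$ at $Z$.

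Let $\partial$ be the part of $d_Z$ that preserves loop order. It differentiates a decoration, contracts an edge, or cuts off a tree and evaluates that tree by $Z$. It depends only on the values of $Z$ on trees.

A linear form $x$ on graphs of degree one defines a flow $\dot Z_s=x\circ d_{Z_s}$, and $Z_s+ds\,x$ is a homotopy. These flows are the gauge action of the complete dg Lie algebra dual to $\mathcal G$. So they can be composed. Infinite composites converge if the least vertex number, or the least loop order, on which $x$ is nonzero tends to infinity.

We modify $Z$ by such flows until $y=Z_{M,\phi}-Z$ vanishes.

**Step 1: trees.** Write $\partial=\partial_0+\partial_1+\cdots$, where $\partial_j$ lowers the number of vertices by $j$. The $\partial_0$-cohomology $E_k$ of trees with $k$ vertices consists of trees decorated by $H$.

We claim that $(E_\bullet,\partial_1)$ is exact at $E_k$ for $k\ge3$. For these trees, (2) shows that contracting a leaf cancels cutting it off. So $\partial_1$ only contracts edges that do not meet a leaf. Label the leaves. Subdividing the edge at the first leaf by a vertex decorated by $1$ is then a contracting homotopy on $E_{\ge3}$, up to sign. Taking coinvariants under relabelling proves the claim.

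Suppose $y$ vanishes on trees with fewer than $k$ vertices, and let $y_k$ be its restriction to trees with $k$ vertices. Subtract the equations $Zd=0$ and $Z_{M,\phi}d=0$. This shows that $y\partial$ is quadratic in $y$ on trees, so it vanishes on trees with fewer than $2k$ vertices.

* If $k=1$, then $y_1$ vanishes on cocycles. So $y_1=x\partial_0$ for some $x$.
* If $k=2$, then $y_2$ defines a linear form on $E_2$. Add to $\phi$ an element of $(H\otimes H)^{n-1}$ with the required symmetry. By Poincaré duality this changes the linear form arbitrarily, so we can make it zero. Then $y_2=x\partial_0$ for some $x$. From now on $\phi$ is fixed.
* If $k\ge3$, then $y_k\partial_0=0$ and $y_k\partial_1+y_{k+1}\partial_0=0$. The claim gives $x=x_{k-1}+x_k$ with $x_{k-1}\partial_0=0$ and $y_k=x_{k-1}\partial_1+x_k\partial_0$.

In each case the flow of $x$ removes $y_k$ and does not change the values on smaller trees. So we may assume that $y$ vanishes on all trees.

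**Step 2: cohomology in positive loop order.** We show that $H^0(\mathcal G_g,\partial)=0$ for $g\ge2$. We also show that every class in $H^0(\mathcal G_1,\partial)$ is represented by some $W(\omega)$. The degree count follows [CW, I1].

Let $\mathcal T\subset\mathcal R_Z(\{u\})$ be the cdga of rooted trees. It is preserved by $K$. By (2) and $pi=1$, the inclusion $A\to\mathcal T$ is a quasi-isomorphism.

A graph with $g\ge1$ is a *core*, all of whose valences are at least two, with rooted trees attached. Thus $(\mathcal G_g,\partial)=\mathrm{Core}_g(\mathcal T)$. Here $\mathrm{Core}_g(R)$ is the complex of cores decorated by a cdga $R$, with differential $d_R$ plus edge contraction.

Filtering by the number of vertices shows that $\mathrm{Core}_g$ preserves quasi-isomorphisms. We may therefore replace $\mathcal T$ by a quasi-isomorphic subalgebra $\mathbb R\oplus\bar A\subset A$, with $\bar A$ in positive degrees. For instance, take $\bar A^1$ complementary to $dA^0$, and $\bar A^{\ge2}=A^{\ge2}$.

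Call a vertex *trivial* if it is bivalent and decorated by $1$. Polygons with only trivial vertices form a direct summand in negative degrees. Filter the rest by the number of nontrivial vertices.

In the associated graded complex, a string of $t\geq2$ edges through trivial vertices behaves like $K^t$. Its differential is $K^{t-1}$ for odd $t$ and zero for even $t$. So the strings with $t\geq 2$ form an acyclic complex. Take tensor products over the strings, and then coinvariants under graph automorphisms. The first page of the spectral sequence consists of cores decorated by $H$ that have no trivial vertex.

Such a core has at most $2g-2$ vertices of valence at least three, and every other vertex has a decoration of positive degree. If it has $k$ vertices, its degree is therefore

$$
(n-1)(g-1)-k+\sum_v|a_v|\;\ge\;(n-3)(g-1).
$$

This proves the assertion for $g\ge2$. It also shows that $H^0(\mathcal G_1)=0$ when $H^1=0$.

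For $g=1$, the same filtration shows that every class of degree zero is represented in $\mathrm{Core}_1(\bar A)$. The degree of a polygon is $\sum_v(|a_v|-1)$, so all its decorations have degree one. Averaging over reflections gives a cocycle $c$ of oriented wheels. Its decorations lie in a finite-dimensional space $L\subset\bar A^1$.

Write $c=\sum_{k\ge2}c_k$, with $c_k\in L^{\otimes k}$ cyclically invariant. Then $\mathrm{tr}=\sum_k(-1)^{k-1}k\,c_k$ is a trace on the tensor algebra $T(L^*)$. For the canonical element $\omega\in L\otimes L^*$ we have $c=W(\omega)$, and

$$
0=\partial c=\sum_{k\ge2}(-1)^{k-1}\,\mathrm{tr}\,\mathrm{Str}\big((d\omega+\omega^2)K(\omega K)^{k-1}\big).
$$

The unique decoration of degree two marks a starting point on each wheel. So $\mathrm{tr}(\rho w)=0$ for every coefficient $\rho\in T(L^*)$ of $d\omega+\omega^2$ and every nonempty word $w$. Also $\mathrm{tr}\,\rho=0$, since $\rho$ is a linear term plus commutators.

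Hence $\mathrm{tr}$ descends to the quotient $\Lambda$ of $T(L^*)$ by these coefficients and all sufficiently long words. Over $\Lambda$, the element $\omega$ is a flat connection, as required.

**Step 3: induction on loop order.** Suppose $y$ vanishes in loop orders below $g$, where $g\ge1$. Then $y\partial=0$ on $\mathcal G_g$. If $y$ also vanishes on $H^0(\mathcal G_g)$, then $y=x\partial$ on $\mathcal G_g$, with $x$ supported in loop order $g$. The flow of $x$ removes this part of $y$ and leaves lower orders unchanged.

By Step 2, the only possible obstructions are the numbers $y(W(\omega))$, and there are none if $H^1=0$. The map $p_\omega$ depends only on the values on trees, where $Z$ and $Z_{M,\phi}$ agree. Their volumes agree by the hypothesis, Lemma 3 and Theorem 4. So $y(W(\omega))=0$. ∎

### Proof of Theorem A

We may take $f$ smooth. Put $A=\Omega(N)$ and $\alpha=f^*$, and let $Z$ be the partition function of a propagator on $N$. By Theorem 4, $\mathrm{vol}_Z(\omega)=\mathrm{vol}_N(\omega)$.

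The volumes $\mathrm{vol}_N(\omega)$ and $\mathrm{vol}_M(\omega)$ differ by $\ell$ of the equivalence that $f$ induces on twisted simplicial cochains. Let $\Gamma\subset\exp\mathfrak n$ be the holonomy group of $\omega$. Up to changes of frame in $\exp\mathfrak n$, this equivalence is defined over $\mathbb Z\Gamma$.

The group $\Gamma$ is finitely generated, torsion-free and nilpotent. By Farrell and Hsiang [FH], the Whitehead group of such a group vanishes. That is, $K_1(\mathbb Z\Gamma)$ is generated by $\pm\Gamma$. Since $\ell$ vanishes on $\pm\Gamma$, the two volumes agree.

Theorem 5 now gives a homotopy from $Z$ to some $Z_{M,\phi}$. Restrict it along $A_H\to A$, and apply Lemma 2 and §2.3. ∎

**Remark 6.** If $n$ is even and $\chi(N)=0$, one can drop unimodularity by allowing loop edges in $\mathcal S$. They are weighted by a form $\eta$ on $N$ with $d\eta=\Delta_{uu}$. Such an edge is just a decoration in $\Omega(N)$, and our homotopy is defined over $\Omega(N)$. So the conclusion still holds, with $f^*\eta$ used on $M$.

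**Remark 7.** The rational homotopy type alone does not determine $Z_M$. Let $Y$ be zero surgery on the trefoil. There is a homology equivalence $Y\times S^2\to S^1\times S^2\times S^2$.

Take $\omega=xe$ over the quotients of $\mathbb R[[x]]$, where $e$ generates integral $H^1$. Suppose the two partition functions on $A_H$ were homotopic. Theorem 4 and the proof of Lemma 3 would give an equivalence of twisted cochain complexes whose torsion has the form $c\,e^{\lambda x}$. But these complexes are acyclic over $\mathbb R((x))$. By Milnor's Alexander polynomial formula and the product formula, the ratio of their torsions is $(e^x-1+e^{-x})^{\pm2}$, up to factors of that form. This is a contradiction.

## 6. Configuration spaces over $\mathbb R$

The next lemma is a version of the model theorem of [CW, I1]. We give a short proof that also covers homotopies.

**Lemma 8.** *Let $Z$ be a homotopy on a model $A$, with one end equal to $Z_{M,\phi}$. Evaluation at that end, followed by integration, gives quasi-isomorphisms $\mathcal R_Z(U)\to\Omega(\mathrm{Conf}_UM)$.*

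*Proof.* We use induction on $U$. For $U=\emptyset$ the map is $B\to\mathbb R$. Let $U=U'\sqcup\{u\}$, and consider the subcomplex

$$
\mathcal Q=\mathcal R_Z(U')\otimes\Big(i(H)_u\oplus\bigoplus_{w\in U'}\mathbb R\,\phi_{uw}\Big)\subset\mathcal R_Z(U).
$$

Let $K$ act on $\mathcal R_Z(U)$ in the variable $u$. By (1),

$$
[d,K]\gamma=\gamma+(-1)^n\int_v\Delta_{uv}\gamma_v+\sum_{w\in U'}\pm\,\phi_{uw}\,\frac{\partial\gamma_v}{\partial\phi_{wv}}\Big|_{v=w},
$$

where $\gamma_v$ is $\gamma$ with $u$ renamed $v$. The last two terms lie in $\mathcal Q$. So $H(\mathcal Q)\to H(\mathcal R_Z(U))$ is surjective.

The space $\mathrm{Conf}_UM$ is the complement in $\mathrm{Conf}_{U'}M\times M$ of disjoint copies of $\mathrm{Conf}_{U'}M$, one for each $w\in U'$. By induction, $\mathcal R_Z(U')\otimes H$ computes the cohomology of this product.

The form $\phi_{uw}$ represents, up to sign, the Thom class of the $w$-th copy. By the Thom isomorphism, the quotient of $\mathcal Q$ by $\mathcal R_Z(U')\otimes H$ computes the shifted relative cohomology. So $\mathcal Q\to\Omega(\mathrm{Conf}_UM)$ is a quasi-isomorphism. Together with the surjectivity above, this proves the lemma. ∎

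Apply Lemma 8 to both ends of the homotopy constructed in the proof of Theorem A. We get quasi-isomorphisms, natural in $U$,

$$
\Omega(\mathrm{Conf}_UM)\longleftarrow\mathcal R_Z(U)\longrightarrow\Omega(\mathrm{Conf}_UN).\tag{5}
$$

For one point they induce $f^*$ on cohomology.

### The Lambrechts–Stanley algebra

Now let $H^1(M)=0$, and let $P$ be a rational Poincaré duality model of $M$. Thus $P$ is a finite-dimensional connected cdga, quasi-isomorphic to $A_{PL}(M)$, with a closed orientation that induces a perfect pairing on $P$. Let $\Delta^P\in P\otimes P$ be its diagonal.

The algebra $G_P(U)$ is generated over $P^{\otimes U}$ by elements $\theta_{uv}=(-1)^n\theta_{vu}$ of degree $n-1$. Its differential satisfies $d\theta_{uv}=\Delta^P_{uv}$, and its relations are

$$
\theta_{uv}^2=0,\qquad (a_u-a_v)\theta_{uv}=0,\qquad \theta_{uv}\theta_{vw}+\theta_{vw}\theta_{wu}+\theta_{wu}\theta_{uv}=0 .
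$$

Rescaling the orientation only rescales the $\theta_{uv}$. So we may assume that it matches the orientation of $M$.

Let $A$ be a rational Sullivan model of $M$ tensored with $\mathbb R$. It has quasi-isomorphisms to $\Omega(M)$ and to $P_{\mathbb R}$. Choose $\kappa\in P_{\mathbb R}^{\otimes2}$ with the symmetry of a propagator and with $d\kappa=\Delta-\Delta^P$.

The substitution $\phi\mapsto\phi+\kappa$ maps $\mathcal F(U)$ to the graph algebra built from $(P_{\mathbb R},\Delta^P)$. It respects (1), because $\kappa_{uu}=0$ for odd $n$ and $\phi_{uv}^2=0$ for even $n$.

Compose it with Idrissi's map [I1] to $G_P(U)\otimes\mathbb R$. That map sends $\phi_{uv}$ to $\theta_{uv}$, evaluates isolated internal vertices by the orientation, and kills graphs with any other internal vertex. It is a chain map: at a univalent internal vertex cutting cancels contraction, and at a vertex of higher valence the contractions sum to zero by the relations.

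For $U=\emptyset$ we obtain a partition function on $A$. By Theorem 5 it is joined by a homotopy $Z$ to some $Z_{M,\phi}$. The usual Arnold normal form gives

$$
G_P(U)=G_P(U')\otimes\Big(P_u\oplus\bigoplus_{w\in U'}\mathbb Q\,\theta_{uw}\Big).
$$

So the induction in Lemma 8 applies equally with target $G_P(U)\otimes\mathbb R$. We get natural quasi-isomorphisms

$$
\Omega(\mathrm{Conf}_UM)\longleftarrow\mathcal R_Z(U)\longrightarrow G_P(U)\otimes\mathbb R.\tag{6}
$$

For one point, the induced isomorphism on cohomology is defined over $\mathbb Q$.

## 7. Descent to $\mathbb Q$

A real equivalence does not in general imply a rational one. We use the unipotent descent argument of Sullivan [Su] and Halperin–Stasheff [HS]. The new point is to apply it to the whole diagram of configuration spaces. An automorphism of this diagram that is trivial on $H(M)$ turns out to be unipotent.

Fix $r$. A *diagram* is a functor from the poset of nonempty subsets of $\{1,\dots,r\}$ to cdgas. Put $\mathcal D(U)=A_{PL}(\mathrm{Conf}_UM)$.

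**Proposition 9.** *Let $\mathcal D'$ be a diagram of nonnegatively graded rational cdgas. Suppose a zigzag of quasi-isomorphisms joins $\mathcal D\otimes\mathbb R$ to $\mathcal D'\otimes\mathbb R$, and that on singletons it induces cohomology isomorphisms defined over $\mathbb Q$. Then $\mathcal D(U)$ and $\mathcal D'(U)$ are quasi-isomorphic over $\mathbb Q$.*

*Proof.* Forget units for the moment.

**Step 1: unipotence.** Consider a zigzag of quasi-isomorphisms from $\mathcal D\otimes F$ to itself, where $F$ is any field containing $\mathbb Q$. Assume it induces the identity on the cohomology of singletons. We claim that it acts unipotently on every $H(\mathcal D(U))\otimes F$.

For $U=U'\sqcup\{u\}$ with $U'\neq\emptyset$, let $T(U,u)$ be the cohomology, with coefficients in $F$, of the cone of the multiplication map

$$
\mathcal D(U')\otimes\mathcal D(\{u\})\to\mathcal D(U).
$$

The zigzag acts on $T(U,u)$. It respects the long exact sequence, the module structure over $H(\mathcal D(U'))$, and the maps $T(\{w,u\},u)\to T(U,u)$.

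The lowest degree part of $T(\{w,u\},u)$ is the line spanned by the Thom class. This line injects into $H(M)\otimes H(M)$, so it is fixed pointwise. By the Thom isomorphism, the images of these Thom classes form a basis of $T(U,u)$ over $H(\mathcal D(U'))\otimes F$. The claim follows by induction on $U$, using the long exact sequence.

**Step 2: a torsor.** Diagrams without units are algebras over a coloured operad. It has one operation $(U_1,\dots,U_k)\to U$ whenever $k\geq1$ and all $U_j\subset U$. Its bar construction is finite-dimensional in each arity, because the poset is finite.

Transfer the structures of $\mathcal D$ and $\mathcal D'$ to their cohomology, as algebras over the bar–cobar resolution of this operad. We use the standard consequence of homotopy transfer and rectification in characteristic zero ([LV, §§10.3–10.4, 11.4]; see [BM] for coloured operads). Over any field $F\supset\mathbb Q$, an isomorphism on cohomology is induced by a zigzag exactly when it is the linear part of an $\infty$-isomorphism of the transferred structures.

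The $\infty$-isomorphisms with the prescribed linear part on singletons are given by polynomial equations over $\mathbb Q$ in countably many variables. They form an affine scheme $\mathbf X$, which has a real point by hypothesis. So $\mathbf X$ is a torsor under the affine group scheme $\mathbf G$ of $\infty$-automorphisms of $H(\mathcal D)$ whose linear part is the identity on singletons.

The kernel of the linear part $\mathbf G\to GL(\bigoplus_UH(\mathcal D(U)))$ is pro-unipotent, by the filtration of the bar construction. The image is an algebraic group. Its points lift to $\mathbf G$ after a field extension, so it is unipotent by Step 1.

Hence $\mathbf G$ is the limit of a sequence of surjections of unipotent algebraic groups. A torsor under a unipotent group over $\mathbb Q$ has a rational point. Applying this to the successive kernels produces a point of $\mathbf X(\mathbb Q)$. So $R=\mathcal D(U)$ and $R'=\mathcal D'(U)$ are quasi-isomorphic over $\mathbb Q$ as algebras without unit.

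**Step 3: units.** Adjoin units, and choose a cofibrant cdga $Q$ with quasi-isomorphisms to $\mathbb Q\oplus R$ and $\mathbb Q\oplus R'$ that realize this zigzag. Let $e\in Q^0$ be a cocycle representing the old unit. The projections to $R$ and $R'$ send $e$ to $1$. Since localization is exact, they induce unital quasi-isomorphisms

$$
R\leftarrow Q[e^{-1}]\to R'.
$$

A Sullivan model of $R$ is cofibrant among $\mathbb Z$-graded cdgas. It is therefore also a model of $R'$. ∎

**Proof of Theorem C.** The de Rham comparison between $A_{PL}\otimes\mathbb R$ and $\Omega$ is natural for smooth maps. Apply Proposition 9 to (5) for part 1, and to (6) for part 2. ∎
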